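# Deterministic Graph Connectivity via Vertex Sketches: A Tight Bound on the Number of Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We study deterministic adaptive sketching of an $n$-vertex graph. In each round, every vertex broadcasts $b$ bits, computed in an arbitrary way from its neighborhood and the earlier messages. This model is also known as the broadcast congested clique. With shared randomness, one round of $O(\log^3 n)$-bit messages decides connectivity. For deterministic protocols, two rounds of $O(\log n)$-bit messages had not been ruled out.

We prove the following.

- Every deterministic $r$-round protocol for connectivity needs messages of $n^{\Omega(1/r)}/(r\log n)$ bits. Messages of $O(n^{1/r}\log n)$ bits are known to suffice.
- For every $\log n\le b\le n$, the deterministic round complexity of connectivity is $\Theta(\log n/\log b)$. In particular, the $O(\log n/\log\log n)$-round algorithm of Jurdziński and Nowicki is optimal among deterministic algorithms, even those with polylogarithmic messages.

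The lower bounds hold for the yes/no problem on simple graphs.

## 1 Introduction

Assadi, Chakrabarty, and Khanna [ACK] asked how much adaptivity is needed to solve graph connectivity with deterministic sketches. They gave an $O(r)$-round algorithm making $\tilde O(n^{1+1/r})$ queries, and a corresponding lower bound for OR queries. Such a lower bound depends on the form of the measurements. In this paper, the measurements are local to a vertex and otherwise unrestricted.

- **Vertex sketches.** Each vertex of a simple undirected graph on $\{1,\dots,n\}$ knows the names of its neighbors. In each of $r$ rounds, all vertices simultaneously broadcast $b$ bits. A message is any function of the sender's name, its neighborhood, and the earlier rounds. The transcript must determine the answer.

**Problem 1 (Graph connectivity).** Decide whether the input graph is connected.

Lower bounds for Problem 1 apply to finding the components or a spanning forest. They also apply, up to one round of $O(\log n)$-bit messages, when each vertex produces its own part of the output.

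The randomized sketch of Ahn, Guha, and McGregor [AGM] solves Problem 1 in one round. The known deterministic protocols with short messages are much slower. They merge components repeatedly, and each round reduces the number of unfinished components by a factor polynomial in $b$. This leads to the following question.

> *Can a few rounds of adaptivity replace randomness in sketching connectivity, or is repeated merging the best that a deterministic protocol can do?*

### 1.1 Motivation and Perspective

- The lower bound of [ACK] rests on the difficulty of finding one edge at each vertex. Here that task is trivial, since a vertex can name a neighbor. The hardness must come from the global structure of the graph.
- Two-party arguments cannot answer the question. Connectivity has an $O(n\log n)$-bit deterministic two-party protocol, so they give at most $rb=\Omega(\log n)$.
- Jurdziński and Nowicki [JN] asked whether components can be computed in $o(\log n/\log\log n)$ rounds of the broadcast congested clique. We settle this for deterministic algorithms.

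### 1.2 Our Results

> **Result 1.** Any deterministic $r$-round protocol for Problem 1 needs messages of $n^{\Omega(1/r)}/(r\log n)$ bits. The formal statement is Theorem 1.

Together with known algorithms, this determines the number of rounds.

> **Result 2.** For $\log n\le b\le n$, the deterministic round complexity of Problem 1 is $\Theta(\log n/\log b)$.

| Deterministic protocols | Upper bound | Earlier lower bound | This paper |
|---|---|---|---|
| Bits, for constant $r\ge2$ | $O(n^{1/r}\log n)$ [MT] | $\Omega(\log n)$ [PP] | $n^{\Omega(1/r)}$ |
| Rounds, for $\log n\le b\le\mathrm{polylog}\,n$ | $O(\log n/\log\log n)$ [JN] | $2$ [RT] | $\Omega(\log n/\log\log n)$ |

The hidden constant in the exponent is very small, and we do not optimize it. For $r=1$, the $\Omega(n^{1/3})$ bound of [RT] is stronger. The randomized round complexity with $O(\log n)$-bit messages remains open.

### 1.3 Technical Overview

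**Eliminating a round.** We choose a $1/\mathrm{poly}(r,b,\log n)$ fraction of the vertices as *survivors*. We then map graphs $H$ on the survivors to graphs $\Phi(H)$ on all vertices. The map preserves connectivity, and the first-round messages on $\Phi(H)$ do not depend on $H$.

A survivor keeps its message fixed by changing its edges to private leaves. It takes these edges from a list, and announces the index, its *label*, in the next round. The labels determine everything that the non-survivors see, so everyone can simulate them. The length of the labels grows only additively with each round.

**Edges are seen twice.** The leaves notice these changes, and so does any vertex that compensates for them. For example, if each vertex sends a signed sum of edge weights, the messages in every component sum to zero. A change at one vertex must then be paid for elsewhere. We cannot pass the payment along paths, because these would connect the survivors.

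Instead we use *tokens*. A token is a small star whose center can attach to almost any large enough vertex set without changing its message. Moving a token carries a payment between two components without joining them. The main construction is a *bank*. It assigns a low-dimensional integer vector to each token, and it accepts every collection of tokens with the correct sum without changing any message. Thus it imposes a linear conservation law on an arbitrary protocol. The remaining imbalance is then cancelled by a counting argument.

**Keeping the loss per round fixed.** Gadget vertices have small degree, but need all subsets of their potential neighborhood to be allowed. Survivors have larger degree, but choose their own neighborhoods, so a dense family of allowed sets is enough. We maintain these two properties separately, with essentially the same degrees in every round. Each round therefore costs the same factor in the number of vertices.

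### 1.4 Related Works

The closest results are the one-round lower bounds [NY, Yu, RT] and the multi-round bound of [PP]. Section 5 discusses them, along with the sources of the tools we use.

### 1.5 Notation

Logarithms are in base 2. The random set $X_p$ contains each element of $X$ independently with probability $p$, and $V(x)$ denotes $V_{x/|V|}$. A random set $B$ is *$(\lambda,p)$-spread* if $\Pr[S\subseteq B]\le\lambda p^{|S|}$ for every nonempty $S$. When $\lambda=1$ we say *$p$-spread*. We identify sets with their indicator vectors.

## 2 Lower Bound for Graph Connectivity

This section reduces the following theorem to a round elimination lemma.

**Theorem 1.** *There is an absolute constant $c_0$ such that every deterministic $r$-round protocol with $b$-bit messages for connectivity on $n\ge4$ vertices satisfies $n\le(rb\log n)^{c_0r}$.*

For $b\ge\log n$, either $r\ge\log n$ or $rb\log n\le b^3$. So Theorem 1 gives the lower bound in Result 2.

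The upper bound is due to [JN] for $b<\log^2n$, and to [MT] for larger $b$. In the latter protocol, each vertex announces edges to $k=\Theta(b/\log n)$ different current components, or to all adjacent ones if there are fewer. The number of unfinished components drops by a factor $k$ per round.

### 2.1 Round Elimination

From now on the protocol has $n_0+1$ vertices, and $n\le n_0$ is the size of the current vertex set $V$. Let $\sigma$ be the least integer that is at least $r^4$, $b^4$, $\log^4n_0$, and a sufficiently large absolute constant. In the sequence
$$\sigma,\ d,\ a,\ k_1,\ k_2,\ k_3,\ k_4,\ L,\ M,\ P,\ Q,$$
each term is the 100th power of the previous one. Put $\kappa_t=(t+1)\sqrt\sigma$. Asymptotic notation refers to $\sigma\to\infty$.

There is a special *root* $*\notin V$. To *anchor* a vertex is to join it to the root.

**Definition 2.1.** A *level-$t$ instance* consists of a graph $\Gamma$ on $V\cup\{*\}$ containing all edges at the root, a number $\rho$, and a partial *label function* $g_v$ on subsets of $V\cup\{*\}$ for each $v\in V$. The function $g_v$ ignores $v$ itself. Sets in its domain are *valid* for $v$. We require $(1-t/\sigma)M\le\rho P\le M$, and the following for every $v\in V$.

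- **(I1)** In $\Gamma$, the vertex $v$ has at most $tn/\sigma$ non-neighbors in $V\setminus\{v\}$.
- **(I2)** Every set with at most one element of $V$ is valid. With probability at least $1-1/L$, all subsets of $V(L)\cup\{*\}$ are valid.
- **(I3)** There are at most $2^{\kappa_t}$ labels. With probability at least $1/2$ over $X=V(P)$, we have $\Pr[g_v(X_\rho)=0\mid X]\ge2^{-\kappa_t}$.

An input is a graph $H$ on $V\cup\{*\}$ in which each $v\in V$ has a valid neighborhood. The task is to decide whether $H\cap\Gamma$ is connected. In a *protocol* for the instance, each $v\in V$ sends $b$ bits per round, and in the first round it also sends the label of its neighborhood. The root is silent. A 0-round protocol has an empty transcript.

**Lemma 2.2 (Round elimination).** *Let $t<r$ and $j\ge1$. If a level-$t$ instance with $n\ge Q^2$ has a $j$-round protocol, then some level-$(t+1)$ instance on a subset of $V$ of size at least $n/Q$ has a $(j-1)$-round protocol.*

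*Proof of Theorem 1.* Make one vertex the root, take $\Gamma$ complete, and set $\rho=M/P$. Let $g_v(N)$ indicate whether $*\in N$. This is a level-0 instance. The labels reveal the root's neighborhood, so everyone can simulate the root.

If $n_0\ge Q^{r+1}$, then $r$ applications of Lemma 2.2 give a level-$r$ instance with a 0-round protocol. By (I1), its graph $\Gamma$ has an edge $uv$ inside $V$. Anchor every vertex except $u$. The resulting graph is disconnected, and adding $uv$ connects it. Both graphs are inputs by (I2), a contradiction. Hence $n_0<Q^{r+1}=(rb\log n_0)^{O(r)}$. ∎

### 2.2 Simple Tools

The next four lemmas are proved in Appendix A.

**Lemma 2.3 (Kernels).** *Let $\Pr[X_p\in\mathcal F]\ge\alpha>0$, with $p<1/2$, and let $U\subseteq X$. There are a set $C\subseteq X$ and a family $\mathcal G$ of subsets of $U\setminus C$ such that:*

- *$C\cup B\in\mathcal F$ for every $B\in\mathcal G$;*
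- *$\Pr[(U\setminus C)_p\in\mathcal G]\ge2^{|C\cap U|}\alpha$;*
- *$(U\setminus C)_p$, conditioned on lying in $\mathcal G$, is $2p$-spread.*

*If $U=X$, one can take $\mathcal G=\{N\setminus C:C\subseteq N\in\mathcal F\}$.*

**Lemma 2.4 (Pools).** *Let $B\subseteq V$ be $(\lambda,2p)$-spread, and put $x=p|V|$.*

*(a) The set $V(y)$ contains a set in the support of $B$, except with probability at most $\lambda^2(e^{4x^2/y}-1)$.*

*(b) Suppose $\lambda=1$, $x\le M$, and $B$ is $V_p$ conditioned on a family $\mathcal H$ of probability $\alpha$. Then with probability $1-o(1)$, the set $X=V(P)$ satisfies $\Pr[X_{x/P}\in\mathcal H\mid X]\ge\alpha/4$.*

**Lemma 2.5 (Exchange).** *Let $\varphi$ be a function on $\{0,1\}^K$ or $\{0,1,2\}^K$ with at most $2^s$ values. Call coordinate $i$ stuck at $y$ if some symbol never occurs in position $i$ within $\varphi^{-1}(\varphi(y))$. For uniform $y$, the expected number of stuck coordinates is at most $2s$.*

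**Lemma 2.6 (Patterns).** *Let $\mathcal A\subseteq2^X$ have density $\alpha\ge2^{-\sigma}$, and let $q\ge2$ and $0<\beta<1$. Let $R$ contain each element of $X$ independently, with probabilities at most $\beta/(12\sigma q)$. With probability at least $1-2\beta$, either $|R|>q$, or every $h\subseteq R$ satisfies $x\cup h\in\mathcal A$ for at least an $\alpha/8$ fraction of the sets $x\subseteq X\setminus R$.*

## 3 Tokens and the Bank

Fix an instance and a protocol as in Lemma 2.2. For a valid set $N$, let $f_v(N)$ record:

- the label and first-round message of $v$ on neighborhood $N$;
- the number of $\Gamma$-neighbors of $v$ in $N\cap V$, and the least of them, if any.

The function $f_v$ has at most $2^\sigma$ values. We call its value on the neighborhood of $v$ the *report* of $v$. The goal of this section is the bank, Lemma 3.6.

### 3.1 Tokens and Sites

**Definition 3.1.** A *token* is a triple $(w,C,m)$. It has a *center* $w\in V$, a *kernel* $C\subseteq V\setminus\{w\}$ of size at most $3\sigma$, and a value $m$ of $f_w$. A *petal* is a set $B$ with $f_w(C\cup B)=m$. We require that:

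- $V(a)$ contains a petal with probability at least $1-2^{-\sigma}$;
- $m$ records more than $3\sigma$ $\Gamma$-neighbors, the least of which lies in $C$.

In particular, the kernel and every petal contain a $\Gamma$-neighbor of $w$.

**Lemma 3.2.** *For each ordered pair $(u,w)$ there is a random trial which either fails or returns tokens*
$$\tau^0_{uw}=(w,C_{uw},m),\qquad \tau^1_{uw}=(w,C_{uw}\cup\{u\},m).$$
*Here $u\notin C_{uw}$, and $C_{uw}$ is contained in a sample of $V(d)$. For uniform $u,w$, the trial fails with probability at most $2\sigma^{-10}$.*

*Proof.* Fix $w$ and put $p=d/n$. Split the valid subsets of $V$ according to $f_w$. Within each class, repeatedly apply Lemma 2.3 with $U=V$, and remove as one *part* all remaining sets that contain the kernel found. When a kernel of size more than $2\sigma$ appears, the remainder of its class has probability at most $2^{-2\sigma}$. So parts with such kernels have total probability at most $2^{-\sigma}$.

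The trial draws $N=V(d)\cup\{u\}$ and takes the kernel $C$ and value $m$ of its part. For uniform $u$, a given pair with $u\in N$ has probability $\Pr[V(d)=N]/d$. The trial fails in the following cases.

- The set $N$ is invalid, contains $w$, or has at most $3\sigma$ $\Gamma$-neighbors of $w$. By (I1) and (I2), this has probability $O(1/L)$.
- We have $|C|>2\sigma$ or $u\in C$. This has probability at most $n2^{-\sigma}+2\sigma/d$.
- Conditioned on lying in this part, $V(d)$ contains $u$ with probability less than $p\sigma^{-10}$. This has probability at most $np\sigma^{-10}/d=\sigma^{-10}$.

Otherwise, let $N'$ be $V(d)$ conditioned on the part. Then $N'\setminus C$ is $2p$-spread. Conditioned also on $u\in N'$, the set $N'\setminus(C\cup\{u\})$ is $(2\sigma^{10},2p)$-spread. By Lemma 2.4(a), $V(d^3)$ contains a petal for either triple with probability at least $1/2$. The set $V(a)$ can be coupled to contain $\sigma$ independent copies of $V(d^3)$, which gives the first requirement.

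The least $\Gamma$-neighbor lies in every set of the part. By spreadness it lies in $C$. ∎

A *random token* is $\tau^i_{uw}$ for uniform $u,w,i$, conditioned on success. In a graph, a token's center is joined to its kernel.

A *site* $S=(A,z)$ is a clique on $A\cup\{z\}$, where $z\notin A$ is its *handle*. A *random site* has $A=V(a)$ and an independent uniform $z$. To *place* a token at $S$ is to join its center to a petal inside $A$, fixed in advance for each token and site.

A collection of sites and tokens is *sound* if:

- their vertex sets are pairwise disjoint;
- each site has $z\notin A$ and $|A|\le2a$, and is connected in $\Gamma$;
- every token has a petal at every site;
- whichever tokens are placed at a site, its vertices have valid neighborhoods, whether or not they are anchored.

**Lemma 3.3.** *A collection of at most $k_4^2$ independent random sites and tokens is sound with probability at least $1-1/k_4$.*

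*Proof.* Each object contains a given vertex with probability $O(a/n)$. So disjointness fails with probability $O(k_4^4a^2/n)$. By (I1), any two vertices have at least $n/2$ common $\Gamma$-neighbors. Except with probability $n^2e^{-a/2}$, every pair has one in $A$. The size and petal conditions also fail with probability exponentially small in $\sigma$.

Generate the tokens by repeating trials. Except with probability $2^{-\sigma}$, their centers are among $L/2$ independent uniform vertices. Hence the potential neighbors of a site vertex can be coupled inside $V(L)$, with exponentially small error. By (I2), validity fails somewhere with probability $O(ak_4^2/L)$. ∎

For a set $T$ of tokens placed at $S$, let $\varphi_S(T)$ consist of $|T|$ and the reports of the vertices of $A$. It has at most $2^{3a\sigma}$ values. When we apply Lemma 2.5 to a random collection, we take $\varphi_S$ to be constant if the collection is not sound.

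### 3.2 Wires, Forks, and Boxes

A *kit* is a site $S$ with $k_3$ tokens. It *fits* a token $\tau$ if together they are sound, and some sets $T^0,T^1$ of kit tokens satisfy
$$\varphi_S(T^0\cup\{\tau\})=\varphi_S(T^1).$$
Fix one such choice for each token and kit. Its *wire* is the pair $W^0=T^0\setminus T^1$, $W^1=T^1\setminus T^0$. Since $|T^1|=|T^0|+1$, the set $W^1$ is nonempty.

A *$k$-frame* is a site $S$ with two lists $\Lambda_1,\Lambda_2$ of $k$ tokens each. Let $c\in\{0,1\}$, and suppose the frame is sound together with $\tau$. A *$c$-fork* for $\tau$ consists of three sets $y^0,y^1,y^2\subseteq\{\tau\}\cup\Lambda_1\cup\Lambda_2$ such that:

- all three have the same value of $\varphi_S$, and $y^0(\tau)=c$;
- for $i=1,2$, the set $y^i$ differs from $y^0$ at $\tau$, and otherwise only inside $\Lambda_i$.

We fix one $c$-fork whenever there is one. Random kits and frames consist of independent random sites and tokens.

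**Lemma 3.4.** *A random kit fits a random token except with probability $O(a\sigma/k_3)$. For $k\in\{k_1,k_2\}$ and either $c$, a random token has a $c$-fork on a random $k$-frame except with probability $O(a\sigma/k)$.*

*Proof.* Apply Lemma 2.5 to $\varphi_S$ on subsets of $\tau$ and the kit tokens. These tokens are exchangeable, so $\tau$ is stuck with probability at most $6a\sigma/k_3$. If the collection is sound and $\tau$ is not stuck, the kit fits.

For a frame, choose a uniform subset $y$ of its tokens and $\tau$. Fix $y$ on $\Lambda_2$ and apply the same argument to $\{\tau\}\cup\Lambda_1$. Then exchange the roles of the lists. Except with probability $O(a\sigma/k)$, the set $y$ can serve as $y^0$. If there is no $c$-fork, at least half of all $y$ fail. ∎

We will need many copies of one fork, although its vertices exist only once. Give each token $\theta\in\{\tau\}\cup\Lambda_1\cup\Lambda_2$ a fitting kit, with wire $(W^0_\theta,W^1_\theta)$. For $j=0,1,2$, put
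$$O^j=\bigcup_\theta W_\theta^{\,1-y^j(\theta)}.$$
A *box* for these data is a collection of other sites and tokens, with one site called the *sink*. It has three *states*. In state $j$, each of its own tokens is placed at exactly one of its sites, and $O^j$ is placed at the sink. We require all reports in the box to be independent of $j$.

Fix $k\in\{k_1,k_2\}$ and $c$. A *sample* consists of a random token, a random $k$-frame, and a random kit for each of these $2k+1$ tokens. It is *ready* if it has a $c$-fork and all its kits fit. A *candidate* consists of a random sink and $k_4-1$ further samples.

A sample and a candidate *succeed* if they are jointly sound, the sample is ready, and the candidate contains a box for it. A fork is *clonable* if, with its token and frame fixed, random kits and a random candidate succeed with probability at least $1-k_2^{-2}$.

**Lemma 3.5 (Cloning).** *A random token has a clonable $c$-fork on a random $k$-frame, except with probability $O(a\sigma/k)$.*

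*Proof.* Put a ready sample in state $j$ as follows. Place $y^j$ at the frame's site. At the kit site of $\theta$, place $T^1$ if $y^j(\theta)=1$, and $T^0\cup\{\theta\}$ otherwise. Discard kit tokens outside $T^0\cup T^1$. The reports at all these sites are independent of $j$, and the tokens left over are exactly $O^j$.

Now take $k_4$ samples and one sink. Place the leftover tokens of all ready samples at the sink. The other samples contribute nothing in any state. The value of $\varphi$ at the sink is a function on $\{0,1,2\}^{k_4}$. By Lemma 2.5 and symmetry, its first coordinate is stuck with probability at most $6a\sigma/k_4$.

Suppose everything is sound, the first sample is ready, and this coordinate is not stuck. Then three state vectors, with first coordinates $0,1,2$, give the same reports. The sink and the other ready samples form a box for the first sample.

By Lemmas 3.3 and 3.4, the probability that the fork exists but the experiment fails is $O(ka\sigma/k_3)\le k_2^{-3}$. By Markov's inequality, a fork exists but is not clonable with probability at most $1/k_2$. ∎

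### 3.3 The Bank

By Lemma 3.5 and averaging, we can fix a $k_1$-frame $F$ and a $k_2$-frame $F'$ with two properties.

- Every token in the list $\Lambda_1$ of $F$ has a clonable 0-fork and a clonable 1-fork on $F'$. We call these $k_1$ tokens *currencies*.
- With probability at least $1-\sigma^{-10}$, a random token has a clonable 0-fork on $F$. We call such tokens *good*.

For a good token $\tau$, let $\mathrm{val}(\tau)\in\{-1,0,1\}^{k_1}$ be the restriction of $y^0-y^1$ to the currencies.

**Lemma 3.6 (Bank).** *Let $\tau_1,\dots,\tau_\ell$ be good tokens, called customers, whose vertices lie in a set $Z$. Suppose $\ell,|Z|\le n/P$, and let $I_0,J\subseteq\{1,\dots,\ell\}$. Call $I$ balanced if its customers have distinct centers and*
$$\sum_{i\in I}\mathrm{val}(\tau_i)=\sum_{i\in I_0}\mathrm{val}(\tau_i).$$
*There are a set $V_{\rm bank}\subseteq V\setminus Z$ and, for every balanced $I$, a graph $G_I$ such that:*

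*(a) $G_I$ consists of edges within $V_{\rm bank}\cup\{*\}$ and, for each $i\in I$, the edges from the center of $\tau_i$ to one of its petals in $V_{\rm bank}$.*

*(b) Every vertex of $V_{\rm bank}$ has a valid neighborhood, and its report is independent of $I$.*

*(c) In $G_I\cap\Gamma$, the root and the centers of the customers in $I\cap J$ lie in distinct components, which together cover $V_{\rm bank}$. The centers of the customers in $I\setminus J$ are connected to the root.*

*Proof.* We first design a network of boxes, and then embed it in $V$.

A box has a *port* for each token $\theta$ of its fork. In state $j$, this port has *value* $1-y^j(\theta)$, which says which half of the wire the box holds. Two ports for the same token can share a wire if their values always sum to 1. A port of constant value gets a wire of its own, whose unused half is discarded.

**Junctions.** For a currency $\theta$, take three boxes, numbered $0,1,2$, for its $c$-fork on $F'$. For $i=1,2$, wire box 0 to box $i$ at each token of $\Lambda_i$ on which $y^i$ and $y^0$ differ.

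In configuration $j\in\{0,1,2\}$, put box 0 in state $j$. Put box $i\in\{1,2\}$ in state 0 if $j=i$, and in state $i$ otherwise. The wired ports are complementary, and the other ports are constant except for the three $\theta$-ports. Of these, exactly the one on box $j$ has value $1-c$. So $c=0$ gives a *junction* realizing all triples of bits with sum 1, and $c=1$ gives one for sum 2.

**Comparators.** Given input bits $s,s'$, put $e=s-\min(s,s')$. The triples
$$(s,\ 1-\min(s,s'),\ 1-e)\qquad\text{and}\qquad(s',\ 1-\max(s,s'),\ e)$$
have sums 2 and 1. Take two junctions and wire their third ports together. They form a comparator, which delivers $\min(s,s')$ and $\max(s,s')$ to the ports wired to its outputs.

Batcher's network [Bat] sorts $\ell$ bits with $O(\ell\log^2\ell)$ comparators. Its outputs are constant over all inputs with a given sum. Build one such network for each currency.

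**Customers.** For customer $i$, take a box for its 0-fork on $F$. We also build the site of the kit that supplies the wire at its $\tau_i$-port, and call it the *customer site*.

- If $i\in I$, the customer site holds $T^0\cup\{\tau_i\}$. The box is in state 0 and holds $W^1$.
- If $i\notin I$, the customer site holds $T^1$. The box is in state 1 and holds $W^0$.

Wire the box's port for each currency $\theta$ to input $i$ of the sorting network for $\theta$. That input has value
$$y^1(\theta)+\mathbf 1[i\in I]\cdot\mathrm{val}(\tau_i)(\theta),$$
where $y^1$ belongs to the fork of $\tau_i$. The sum of these inputs is the same for all balanced $I$. Hence every balanced $I$ extends to consistent states of all the boxes.

**Embedding.** Choose an independent random kit for each wire, and an independent random candidate for each box. There are at most $\ell L$ such variables, and each contains a given vertex with probability at most $L/n$. The bad events are that a box does not succeed, that a variable meets $Z$, or that two variables intersect.

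Each bad event involves at most $2k_2+2$ variables. The events involving a given variable have total probability at most
$$2k_2^{-2}+L/P+\ell L^3/n\le3k_2^{-2}.$$
The local lemma [MR] avoids all bad events if each has probability at most $1/8$ and the events sharing a variable with it have total probability at most $1/4$. These conditions hold. Let $V_{\rm bank}$ consist of the vertices of all sites and tokens used, other than the customers.

**Anchors.** Anchor the following vertices of $V_{\rm bank}$:

- the handle of every site, except the customer sites of $J$;
- every kernel vertex whose edge to its center is not in $\Gamma$;
- for each $i\in J$, one kernel vertex of one token in the set $W^1$ of its customer wire, chosen to be a $\Gamma$-neighbor of that token's center.

Handles and kernel vertices have fixed neighborhoods, which are valid by soundness and (I2). Each token of the bank is always placed at exactly one site. This proves (a) and (b).

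Each site is connected in $\Gamma$, each center is $\Gamma$-adjacent to its site, and no token joins two sites. A customer site of $J$ reaches the root exactly when it holds $W^1$, that is, when its customer is absent. Every other site always reaches the root. This proves (c). ∎

## 4 Proof of the Round Elimination Lemma

### 4.1 Switches and the Reserve

Run the trial of Lemma 3.2 independently for all ordered pairs. Say that $(u,w)$ *works* if its trial returns two good tokens. In that case put
$$\gamma(u,w)=\mathrm{val}(\tau^1_{uw})-\mathrm{val}(\tau^0_{uw}),\qquad D_u(w)=\{w\}\cup C_{uw}.$$
Otherwise put $\gamma(u,w)=0$ and $D_u(w)=\{w\}$. Write $\gamma_u(N)=\sum_{w\in N}\gamma(u,w)$ and $D_u(N)=\bigcup_{w\in N}D_u(w)$.

By the Markov and Chernoff bounds, we can fix an outcome with two properties.

- For all but $\sigma^{-9}n^2$ ordered pairs, both $(u,w)$ and $(w,u)$ work and $C_{uw}\cap C_{wu}=\emptyset$.
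- For each $u$, every vertex lies in at most $3d$ of the sets $D_u(w)$.

Call $N$ *clean* for $u$ if the sets $D_u(w)$, $w\in N$, are pairwise disjoint and avoid $u$. The second property gives, for $y\le P$ and any fixed $Z$,
$$\Pr[V(y)\text{ is not clean}]=O(P^3/n),\qquad\Pr[D_u(V(y))\cap Z\ne\emptyset]\le3dy|Z|/n.\tag{1}$$

A *switch* is a small graph with two states. In each state it presents some tokens to the bank. There are two kinds.

- An **edge switch** is a pair $\{u,w\}$ such that $(u,w)$ and $(w,u)$ work and have disjoint kernels. In state $i$ it presents $\tau^i_{uw}$ and $\tau^i_{wu}$. So the edge $uw$ is present exactly in state 1. Its *value* is $\gamma(u,w)+\gamma(w,u)$.
- A **star switch** is a triple $(u,N^0,N^1)$, where $N^0,N^1\subseteq V$ have size at most $2P$ and their union is clean for $u$. We require that $f_u(N^0)=f_u(N^1)$, that this value records a $\Gamma$-neighbor, and that $(u,w)$ works for all $w\in N^0\triangle N^1$. In state $i$, the vertex $u$ is joined to $N^i$. Each $w\in N^0\triangle N^1$ presents $\tau^1_{uw}$ if $w\in N^i$, and $\tau^0_{uw}$ otherwise. The vertex set is $\{u\}\cup D_u(N^0\cup N^1)$, and the *value* is $\gamma_u(N^1)-\gamma_u(N^0)$.

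Once its tokens receive petals, a switch has the same reports in both states. Its value is the change in the total $\mathrm{val}$ of the tokens presented. It has at most $P^2$ vertices, and its value lies in $[-8P,8P]^{k_1}$.

Put $n''=\lceil2n/Q\rceil$.

**Lemma 4.1 (Reserve).** *There is a family of disjoint switches with default states, on a vertex set $Z_0$ of size at most $P^4n/Q$, with the following property. Take any signed sum of the values of at most $2Pn''$ switches that avoid $Z_0$. Some choice of states changes the total $\mathrm{val}$ presented by the family, relative to the default, by exactly this sum.*

*Proof.* Build $8Pn''$ batches of switches in turn. Let $\Sigma$ be the set of subset sums of the values in the current batch. While some switch disjoint from all earlier choices has a value $v$ with $|\Sigma\cup(\Sigma+v)|\ge1.5|\Sigma|$, add it to the batch. After $j$ steps,
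$$1.5^j\le|\Sigma|\le(16Pj+1)^{k_1}.$$
So a batch has at most $k_1^2$ switches, which gives the bound on $|Z_0|$.

If $\pm v$ is the value of a switch avoiding $Z_0$, then $|\Sigma\cap(\Sigma-v)|\ge|\Sigma|/2$ for every batch. Independently for each batch, choose default states whose sum is uniform in its set $\Sigma$. A batch can then shift its sum by $v$ with probability at least $1/2$.

There are at most $(16P+1)^{k_1}$ vectors $v$. By the Chernoff and union bounds, some choice of defaults lets at least $2Pn''$ batches serve each of them. Assign a different batch to each term of the signed sum. ∎

Let $U(u)$ be the set of $w$ for which $\{u,w\}$ is an edge switch avoiding $Z_0$. All but $2\sigma^{-9}n^2$ ordered pairs satisfy $w\in U(u)$.

### 4.2 Fixing the Report of One Vertex

A survivor $u$ will have a baseline neighborhood $N_u$ and a special leaf $w_u$, which stands in for the root. Say that $x\subseteq V$ *completes* a set $h\subseteq U(u)\cup\{*\}$ if:

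- $x\cap h=\emptyset$, and $w_u\in x$ exactly when $*\in h$;
- $(u,\ N_u,\ x\cup(h\setminus\{*\}))$ is a star switch avoiding $Z_0$.

Put $p=\rho P/n$ and $\alpha=2^{-\kappa_t-b-2}/(n+1)^2$.

**Lemma 4.2.** *Let $|U(u)|\ge n/2$, and let $Z\supseteq Z_0$ have size at most $n/P^2$. There are sets $C\subseteq N_u\subseteq Y_u$ and a $\Gamma$-neighbor $w_u\in Y_u\setminus C$ of $u$ with the following properties. The set $Y_u$ is clean, $|Y_u|\le4P$, $Y_u\setminus C\subseteq U(u)$, and $D_u(Y_u)$ avoids $Z$. Moreover:*

*(a) There is a list of at most $20L^4/\alpha$ sets $x$, with $C\subseteq x\subseteq Y_u$, such that with probability at least $1-1/(2L)$, every subset of $(V(2L)\cap U(u))\cup\{*\}$ is completed by a set in the list.*

*(b) Let $U^\circ\subseteq U(u)$ and $|Z'|\le n/P^2$. There is a set $C'\subseteq U(u)$ of size at most $2P$, with $Y_u\cup C'$ clean and $D_u(C')$ avoiding $Z'\cup Z_0$, such that $C\cup C'$ completes every member of some family $\mathcal G'\subseteq2^{U^\circ}$. This family satisfies $\Pr[U^\circ_p\in\mathcal G']\ge\alpha/4$, and the conditioned set is $2p$-spread.*

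*Proof.* Consider the clean sets $N\subseteq V$ of size at most $2P$ that have label 0 and satisfy $D_u(N)\cap Z=\emptyset$. By (I3) and (1), $V_p$ is such a set with probability at least $2^{-\kappa_t-2}$. Let $\mathcal F$ consist of those with the most likely value of $f_u$. It has probability at least $\alpha$. Apply Lemma 2.3 with $U(u)$ to get $C$ and $\mathcal G$.

(a) Let $U_1=U(u)\setminus C$, and let $B$ be $(U_1)_p$ conditioned on $\mathcal G$. Take independent random subsets $E_1,E_2,R$ of $U_1$. The sets $E_2$ and $R$ have rates $L/n$ and $2L/n$. The rate of $E_1$ is chosen so that the union of the three has rate $p/(1-p)$. Put
$$Y=B\cup E_1,\qquad X=Y\cup E_2\cup R.$$

Without the conditioning, each element would lie in $B$ with probability $p$, and in $X\setminus B$ with probability $p$. So $B$ would be a uniform subset of $X$. The conditioning therefore reweights $X$ in proportion to the density of $\mathcal G$ in $2^X$. It follows that this density is less than $\alpha/L^2$ with probability at most $L^{-2}$.

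Given $B$ and $X$, each element of $X\setminus B$ lies outside $Y$ independently, with probability at most $6L/M$. Apply Lemma 2.6 to $X\setminus Y$, with $q=6L$ and $\beta=L^{-2}$. Together with (1) and the Chernoff bound, this shows that the following event fails with probability $O(L^{-2})$.

> The set $C\cup X$ is clean, the sets $Y,E_2,R$ are disjoint, and $|E_2\cup R|\le6L$. Every $h\subseteq E_2\cup R$ is *heavy*, meaning that $x\cup h\in\mathcal G$ for at least an $\alpha/(8L^2)$ fraction of the sets $x\subseteq Y$.

By Markov's inequality, with probability $1-o(1)$ over $B,E_1,E_2$, this event fails with conditional probability at most $1/(4L)$. Also with probability $1-o(1)$, we have $|E_1|\le P$, the set $D_u(E_1\cup E_2)$ avoids $Z$, and $E_2$ contains a $\Gamma$-neighbor $w_u$ of $u$. Fix such an outcome. Set $N_u=C\cup B$ and $Y_u=C\cup Y\cup\{w_u\}$.

Sample $\lceil8L^4/\alpha\rceil$ uniform subsets $x$ of $Y$. For a given heavy $h$, none has $x\cup h\in\mathcal G$ with probability at most $e^{-L^2}$. There are at most $(n+1)^{6L}$ sets of size at most $6L$, so some sample covers all the heavy ones. Put $C\cup x$ and $C\cup x\cup\{w_u\}$ in the list for each sampled $x$.

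On the displayed event, every subset of $R\cup\{*\}$ is completed. Indeed, both states of the required switch lie in $\mathcal F$ and inside the clean set $C\cup X$, and they differ only within $U(u)$. Their common report records a $\Gamma$-neighbor, since some member of $\mathcal F$ contains $w_u$. Finally, $V(2L)\cap U(u)$ can be coupled to equal $R$ unless it meets $C$, which has probability $O(LP/n)$.

(b) By spreadness, the members $B$ for which $D_u(B)$ avoids $Z'\cup D_u(Y_u)$ carry at least half the probability of $\mathcal G$. Apply Lemma 2.3 to this subfamily, with the set $U^\circ\setminus C$, to get $C'$ and $\mathcal G'$. Viewing $\mathcal G'$ as a family on all of $U^\circ$ multiplies its probability by at least $(1-p)^{2P}\ge1/2$.

For $h\in\mathcal G'$, the set $C\cup C'\cup h$ lies in $\mathcal F$, and its union with $Y_u$ is clean. Also $w_u\notin C\cup C'$. So $C\cup C'$ completes $h$. ∎

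### 4.3 The New Instance

**Lists.** For each $u$ with $|U(u)|\ge n/2$, apply Lemma 4.2 repeatedly, each time adding $D_u(Y_u)$ to $Z$. Since $|D_u(Y_u)|\le P^2$, this gives at least $n/P^5$ versions whose sets $D_u(Y_u)$ are disjoint. Choose one uniformly, independently for each $u$.

Define a graph $U'$ on these vertices. A pair $uv$ with $v\in U(u)$ is an edge if the list of $u$ completes $\{v\}$ and $\{v,*\}$, and the list of $v$ completes $\{u\}$ and $\{u,*\}$. By Lemma 4.2(a), each list fails for at most $n/L$ vertices. Hence $U'$ misses $O(\sigma^{-9}n^2)$ pairs of $V$. Let $V^\circ$ be the set of its vertices with at most $\sigma^{-2}n$ non-neighbors in $V$. Then $|V^\circ|\ge(1-\sigma^{-2})n$.

For $u\in V^\circ$, apply Lemma 4.2(b) with $U^\circ=U'(u)\cap V^\circ$. Again choose independently among at least $n/P^5$ versions with disjoint sets $D_u(C')$. Add $C\cup C'$ to the front of the list of $u$, with index 0.

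The *leaves* of $u$ are the vertices of $(Y_u\cup C')\cap U(u)$. Its *territory* is $\{u\}\cup D_u(Y_u\cup C')$, which avoids $Z_0$. Each of our two random choices for $u$ uses at most $P^2$ vertices, and uses a given vertex with probability at most $P^5/n$. So we can fix an outcome in which at most $P^8n$ pairs of territories intersect.

**Labels.** For $u\in V^\circ$ and $h\subseteq V^\circ\cup\{*\}$, let $g'_u(h)$ be the index of the first set in the list that completes $h\cap(U'(u)\cup\{*\})$. It is undefined if there is none. Let $\Gamma'$ be $\Gamma\cap U'$ together with all root edges, and put $\rho'=p|V^\circ|/P$.

Then $(1-(t+1)/\sigma)M\le\rho'P\le M$. On $V^\circ$, the three invariants hold with room to spare.

- Each vertex has at most a $t/\sigma+3\sigma^{-2}$ fraction of non-neighbors in $\Gamma'$.
- Sets with at most one element of $V^\circ$ are valid, by Lemma 4.2(a) and the definition of $U'$. Since $V^\circ(L)$ can be coupled inside $V(2L)$, the failure probability in (I2) is at most $1/(2L)$.
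- There are at most $1+20L^4/\alpha\le2^{\kappa_{t+1}}$ labels. Apply Lemma 2.4(b) to the family of all $h\subseteq V^\circ$ with $h\cap U'(u)\in\mathcal G'$. Since $\alpha/16\ge2^{-\kappa_{t+1}}$, the event in (I3) has probability $1-o(1)$.

**Survivors.** Choose a uniform subset $V''\subseteq V^\circ$ of size $n''$. Fix a family $\mathcal E$ and a number $y\le P$, and consider $\Pr[V''(y)\in\mathcal E\mid V'']$.

Its mean is within $O(P^2/n'')$ of $\Pr[V^\circ(y)\in\mathcal E]$. This is because both random sets are uniform given their size, and both sizes are that close to Poisson in total variation. Replacing one element of $V''$ changes the quantity by $O(P/n'')$. By the bounded differences inequality for sampling without replacement, it deviates from its mean by more than $1/M$ with probability at most $e^{-n''/P^4}$. The same holds for a vertex's fraction of non-neighbors. A union bound shows that, with probability $1-o(1)$, all the quantities above change by $O(1/M)$ on passing to $V''$.

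The expected number of intersecting pairs of territories within $V''$ is $O(P^8n''/Q)$. Fix an outcome in which the estimates hold and at most $P^9n''/Q$ vertices belong to such pairs. Delete these vertices, and let $V'$ be the set of *survivors*. The deletion changes each quantity by $O(P^{10}/Q)$.

Thus $|V'|\ge n/Q$, the survivors have disjoint territories, and $(\Gamma',\rho',g')$ restricts to a level-$(t+1)$ instance on $V'$.

### 4.4 The Simulation

Apply Lemma 3.6 with the following data.

- The customers are all tokens of the reserve, and the tokens $\tau^0_{uw},\tau^1_{uw}$ for every survivor $u$ and every leaf $w$ of $u$.
- $Z$ is the union of $Z_0$ and the survivors' territories. Both $|Z|$ and the number of customers are at most $n/P$.
- $I_0$ has the reserve in its default states. For each leaf $w$ of $u$, it has $\tau^1_{uw}$ if $w\in N_u$, and $\tau^0_{uw}$ otherwise.
- $J$ consists of the tokens $\tau^1_{uw}$ with $u\in V'$, $uw\in\Gamma$, and $w\ne w_u$.

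Let $H$ be an input to the new instance. For a survivor $u$, let $h_u$ be its set of neighbors in $H\cap U'$, and let $x_u$ be the set named by its label. Let each leaf $w$ of $u$ present $\tau^1_{uw}$ if $w\in x_u$, and $\tau^0_{uw}$ otherwise. Relative to $I_0$, the total $\mathrm{val}$ presented by the leaves changes by
$$\sum_{u\in V'}\big[\gamma_u(x_u)-\gamma_u(N_u)\big]=\sum_{u\in V'}\big[\gamma_u(x_u\cup h_u)-\gamma_u(N_u)\big]-\sum_{uv\in H\cap U'}\big[\gamma(u,v)+\gamma(v,u)\big].\tag{2}$$

Each bracket on the right is the value of a switch avoiding $Z_0$. Since $|h_u|\le2P$, there are at most $2Pn''$ brackets. By Lemma 4.1, some states of the reserve cancel this change, and so give a balanced set $I$. The left side of (2) depends only on the labels. We therefore choose these states, and hence $I$, as a function of the labels alone.

The graph $\Phi(H)$ on $V\cup\{*\}$ has the following edges.

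1. The edges of $H\cap U'$, and the edges from each survivor $u$ to $x_u$.
2. The edges from each leaf $w$ of $u$ to $C_{uw}$.
3. The edges of the reserve in its chosen states, and the edges of $G_I$.
4. The anchors described next.

Outside the bank, call a vertex *pendant* if it lies in a set $C_{uw}$ of a presented token, or if it is a permanent neighbor of a survivor or star center and presents no token. A pendant vertex has a single fixed neighbor so far. We anchor every pendant vertex of the reserve, and every pendant vertex of a territory whose edge is not in $\Gamma$. We also anchor every vertex that has no role in the construction.

**Claim 4.3.** *$\Phi(H)$ is an input to the old instance, and all its reports are independent of $H$.*

*Proof.* A survivor reports $f_u(x_u\cup h_u)=f_u(N_u)$. A leaf presents one of two tokens with the same value $m$, and the bank gives it a petal. The reserve switches have the same reports in both states. The bank's vertices are covered by Lemma 3.6(b). Every other vertex has a fixed neighborhood with at most one element of $V$, which is valid by (I2). ∎

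**Claim 4.4.** *$\Phi(H)\cap\Gamma$ is connected if and only if $H\cap\Gamma'$ is connected.*

*Proof.* Consider $\Phi(H)\cap\Gamma$ without the edges between survivors. In the reserve, pendant vertices are anchored, and token centers reach the root by Lemma 3.6(c). Each star center has a $\Gamma$-neighbor of one of these two kinds.

A leaf $w$ of $u$ that presents a token of $J$ is $\Gamma$-adjacent to $u$. Its component in the bank contains neither the root nor another customer's center. Every other leaf reaches the root. Among these other leaves, only $w_u$ can be $\Gamma$-adjacent to $u$, and this happens exactly when $u$ is anchored in $H$. Each pendant vertex of a territory has exactly one $\Gamma$-edge.

Hence every vertex reaches a survivor or the root. No two survivors are connected except through the root, and $u$ reaches the root exactly when it is anchored in $H$. Restoring the edges between survivors, which are those of $H\cap\Gamma'$ inside $V'$, proves the claim. ∎

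*Proof of Lemma 2.2.* The survivors simulate the old protocol on $\Phi(H)$. By Claim 4.3, its first round, including the old labels, is known in advance. If $j=1$, the answer is therefore constant, and Claim 4.4 gives a 0-round protocol.

Otherwise, each survivor computes its neighborhood $x_u\cup h_u$ in $\Phi(H)$. In the new first round, it sends its new label and its old second-round message. The new labels determine the neighborhoods of all non-survivors, so everyone can compute their messages in this and all later rounds. The survivors then continue the old protocol. This takes $j-1$ rounds, and the answer is correct by Claim 4.4. ∎

## 5 Related Work

**One-round sketches.** Nelson and Yu [NY] and Yu [Yu] showed that $\Theta(\log^3n)$ bits are optimal with shared randomness, for spanning forest and connectivity respectively. Robinson and Tan [RT] proved a deterministic $\Omega(n^{1/3})$ lower bound. Holm and Lolck [HL] gave a deterministic protocol with $n/3+O(\log n)$ bits. The three lower bounds use vertices with private neighbors that are attached to a small shared set. Our tokens and sites build on this idea.

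**Many rounds.** Pai and Pemmaraju [PP] proved an $\Omega(\log n/b)$ round lower bound for connectivity by a two-party reduction. Assadi, Kol, and Zhang [AKZ] developed round elimination with shared edges for maximal independent set. Their bound holds for randomized protocols, and its exponent decays exponentially in $r$. An argument of that kind cannot apply here, because randomized protocols solve connectivity in one round. The linear and OR queries of [ACK] may involve edges at many vertices at once, so their model is incomparable with ours.

**Tools.** Lemma 2.3 is the standard density-restoring argument [GPW, ALWZ], and Lemmas 2.4 and 2.5 are routine. Lemma 2.6 adapts Korten's harmonic mean method for light patterns [Kor]. We use a more negative power mean in order to control every pattern. The bank is in the spirit of the absorbing method of Rödl, Ruciński, and Szemerédi [RRS].

## A Proofs of the Simple Tools

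*Proof of Lemma 2.3.* By averaging, fix the part of the set outside $U$ so that the remaining family on $U$ has probability at least $\alpha$. Let $N$ be $U_p$ conditioned on this family. Choose a maximal set $C_1$ with $\Pr[C_1\subseteq N]\ge(2p)^{|C_1|}$. By maximality, $N\setminus C_1$ is $2p$-spread given $C_1\subseteq N$. Its support $\mathcal G$ has probability at least $\alpha(2p)^{|C_1|}/p^{|C_1|}$ under $(U\setminus C_1)_p$. Let $C$ be $C_1$ together with the part fixed outside $U$. ∎

*Proof of Lemma 2.4.* Put $q=y/|V|$ and $X=V(y)$. The variable $\xi=\mathbb E_B\big[q^{-|B|}\mathbf 1[B\subseteq X]\big]$ has mean 1. For an independent copy $B'$ of $B$,
$$\mathbb E\xi^2=\mathbb E\,q^{-|B\cap B'|}=\sum_S(1/q-1)^{|S|}\Pr[S\subseteq B]^2\le1+\lambda^2\big(e^{4x^2/y}-1\big).$$
Chebyshev's inequality gives (a).

For (b), take $y=P$ and $\rho=x/P=p/q$. Then
$$\alpha\xi=\sum_{B\in\mathcal H,\ B\subseteq X}\rho^{|B|}(1-p)^{|V|-|B|}.$$
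Since $\rho\ge p$, it follows that
$$\Pr[X_\rho\in\mathcal H\mid X]\ge\alpha\xi\,(1-\rho)^{|X|}(1-p)^{-|V|}.$$
With probability $1-o(1)$ we have $\xi\ge1/2$ and $|X|\le P+P^{2/3}$. In that case $(1-\rho)^{|X|}\ge e^{-x-o(1)}$, while $(1-p)^{-|V|}\ge e^x$. ∎

*Proof of Lemma 2.5.* A class of $\varphi$ with $j$ stuck coordinates has probability at most $(2/3)^j$. So the entropy of $\varphi(y)$, which is at most $s$, is at least $\log(3/2)$ times the expected number of stuck coordinates. ∎

*Proof of Lemma 2.6.* For $F:2^X\to[0,\infty)$, let $F_R(h)$ be the average of $F(x\cup h)$ over $x\subseteq X\setminus R$. Define
$$\Psi_R(F)=\big(\mathbb E_{h\subseteq R}\,F_R(h)^{-q}\big)^{-1/q},$$
with value 0 if some $F_R(h)$ vanishes. This is concave in $F$, and at most $\mathbb EF$. Put $\eta=\beta/\sigma$ and $s=1-\eta$. We claim that
$$\mathbb E_R\,\Psi_R(F)^s\ge\mathbb E\,F^s.\tag{3}$$

Let $\mu(y,y')=((y^{-q}+y'^{-q})/2)^{-1/q}$. We first show that for $\theta\le\eta/(12q)$,
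$$(1-\theta)\Big(\frac{y+y'}2\Big)^s+\theta\,\mu(y,y')^s\ge\frac{y^s+y'^s}2.\tag{4}$$
By homogeneity, take $y=1+z$ and $y'=1-z$, with $0\le z\le1$. Then $\mu\ge1-3qz^2$. For $z\ge1/(2q)$ this follows from $\mu\ge1-z$. For smaller $z$, Taylor's theorem gives $\mu^{-q}\le1+3q^2z^2$, which implies it. As $\mu^s\ge\mu$, the left side of (4) is at least $1-3\theta qz^2\ge1-\eta z^2/4$. By the binomial series, the right side is at most $1-s\eta z^2/2\le1-\eta z^2/4$.

We prove (3) by induction on $|X|$, the empty case being trivial. Pick $i\in X$, and let $F_0,F_1$ be the two restrictions of $F$ at $i$. Condition on $R'=R\setminus\{i\}$, and put $y=\Psi_{R'}(F_0)$ and $y'=\Psi_{R'}(F_1)$. If $i\in R$, then $\Psi_R(F)=\mu(y,y')$. Otherwise, concavity gives $\Psi_R(F)\ge(y+y')/2$. Now (4) and the induction hypothesis give (3).

Finally, take $F=\mathbf 1_{\mathcal A}$. The variable $(\Psi_R(F)/\alpha)^s$ lies in $[0,1]$, and by (3) its mean is at least $\alpha^\eta\ge1-\beta$. So with probability at least $1-2\beta$ it is at least $1/2$, and then $\Psi_R(F)\ge\alpha/4$. If also $|R|\le q$, then
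$$\min_hF_R(h)\ge2^{-|R|/q}\,\Psi_R(F)\ge\alpha/8.\qquad∎$$
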